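\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{A Saint--Venant Theorem for Polyhedra with Twelve Vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $T$ denote torsional rigidity and $S$ surface area in $\R^3$. We prove that, among convex polyhedra with at most twelve vertices and prescribed surface area, the regular icosahedron $R$ is the unique maximizer of $T$. More precisely, a convex polyhedron $P$ with $n\le12$ vertices satisfies
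\[
\frac{T(P)}{S(P)^{5/2}}\le\Bigl(1+\frac{12-n}{70}\Bigr)^{-3/2}\frac{T(R)}{S(R)^{5/2}}.
\]
No tangency, symmetry or combinatorial type is assumed. The proof covers $P$ by overlapping tetrahedral cells, relaxes the torsion problem to these cells, and bounds each cell in terms of its solid angle. The corresponding problem at prescribed volume is not settled here.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^3$ be a convex body, and let $u_\Omega$ solve $-\Delta u_\Omega=1$ in its interior with zero boundary values. The torsional rigidity of $\Omega$ is
\begin{equation}\label{eq:T}
T(\Omega)=\int_\Omega u_\Omega\dd x=\max_{v\in H^1_0}\int_\Omega\bigl(2v-|\nabla v|^2\bigr)\dd x .
\end{equation}
We write $S(\Omega)$ for the surface area and put
\[
J(\Omega)=T(\Omega)\,S(\Omega)^{-5/2}.
\]
By the Saint--Venant and isoperimetric inequalities, the ball maximizes $T$ at given volume and at given surface area. The polyhedral versions of these statements ask whether the Platonic solids are optimal in their natural classes.

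In the plane, the P\'olya--Szeg\H{o} conjecture for polygons \cite{PS} was settled only recently. Gui, Hu and Li \cite{GHL} treated tangential polygons. Wang \cite{W} and Bogosel, Bucur and Fragal\`a \cite{BBF2} then proved the general torsion inequality, and Wang \cite{W} and Li \cite{L} proved the eigenvalue inequality. The cell comparisons in \cite{W,L} rest on conformal mapping, which has no counterpart in space.

In three dimensions, Steiner symmetrization handles tetrahedra and combinatorial octahedra (see \cite{BK}), but it destroys the vertex count of an icosahedron. For the first Dirichlet eigenvalue, D\'iaz-Avalos and Laurain \cite{DL} studied optimal polyhedra numerically, and Osting and Viator \cite{OV} proved local optimality of the cube. With volume in place of $T$, maximization at given surface area is Steiner's classical problem on the regular solids; see \cite{FT,BK}. We know of no earlier sharp inequality for the torsional rigidity of the icosahedron under either normalization, even among nearby competitors.

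We solve the torsional form of Steiner's problem for the icosahedron, in the class of all convex polyhedra with at most twelve vertices. Throughout, $R$ is the regular icosahedron of inradius $1$.

\begin{theorem}[Saint--Venant inequality for twelve vertices]\label{thm:main}
Let $P\subset\R^3$ be a convex polyhedron with $n\le12$ vertices. Then
\begin{equation}\label{eq:main}
J(P)\le\Bigl(1+\frac{12-n}{70}\Bigr)^{-3/2}J(R).
\end{equation}
Moreover, $J(P)=J(R)$ if and only if $P$ is a regular icosahedron.
\end{theorem}

The constraint is on the surface area. Our estimates do not give the analogous statement at prescribed volume, and we make no claim about it. We record two consequences.

\begin{corollary}\label{cor:ball}
Among convex polyhedra with at most twelve vertices contained in a given ball, exactly the inscribed regular icosahedra maximize $T$.
\end{corollary}

\begin{corollary}\label{cor:eig}
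If $P$ is a convex polyhedron with at most twelve vertices, its first Dirichlet eigenvalue satisfies $\lambda_1(P)S(P)>134$.
\end{corollary}

For comparison, the Faber--Krahn and isoperimetric inequalities give $4\pi^3<124.1$.

The scheme of the proof comes from \cite{GHL}. There the domain is cut into cells, and the matching conditions between cells are dropped, which costs nothing for the regular shape. The energy of a cell is controlled through two explicit moments, and an inequality in the angle is summed over the cells.

Two further ingredients are needed for a general polyhedron. First, there is no incenter. We use weighted cells, as in \cite{BBF1}, and enlarge each of them to a tetrahedron. These tetrahedra overlap, like the triangles used by Solynin and Zalgaller \cite{SZ} for logarithmic capacity. The enlargement is legitimate because our trial fluxes take their values in the cone of the cell. Second, a tetrahedral cell has five shape parameters instead of one. We combine an affine transplantation of the icosahedral flux, in the manner of P\'olya and Schiffer \cite{PSc}, with the optimal transport field familiar from the isoperimetric problem in convex cones \cite{FI}. The use of solid angles as an additive constraint goes back to Fejes T\'oth \cite{FT}.

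Section \ref{sec:cells} constructs the cells and proves the relaxation. Section \ref{sec:angle} proves the angular inequality. Section \ref{sec:proof} proves Theorem \ref{thm:main}, and Section \ref{sec:cons} the corollaries. All numerical steps are evaluations of elementary functions at explicit points.

\section{Polyhedra and mixed cells}\label{sec:cells}

A \emph{cell} is a tetrahedron $\Delta$ with a distinguished face, its base. The other three faces are its walls, and their common vertex is its apex. We place the apex at the origin whenever convenient. Let $F(\Delta)$ be the area of the base, $C(\Delta)$ the closed cone spanned by $\Delta$ at the apex, and $\omega(\Delta)$ the solid angle of this cone.

\subsection*{The icosahedral cell}

Write $x=(x',z)\in\R^2\times\R$. Let $K_*\subset\mathbb C=\R^2$ be the equilateral triangle centered at $0$ with one side on $\Re\xi=1$. The pyramid joining the center of $R$ to a face is the cell $\Delta_0$ with base $\sqrt{y_0}\,K_*\times\{1\}$, where
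\[
y_0=\frac{7-3\sqrt5}2=0.145898\ldots
\]
Its base area is $A_0=3\sqrt3\,y_0$, its solid angle is $\pi/5$, and $S(R)=20A_0$.

Let $\av{\cdot}$ denote the mean over $\Delta_0$, and $\E$ the mean over $K_*$. On $\Delta_0$ the variable $z$ has density $3z^2$, and $\xi=x'/(\sqrt{y_0}\,z)$ is uniform on $K_*$ and independent of $z$. Polar integration gives
\begin{equation}\label{eq:mom}
\E|\xi|^2=1,\quad\E|\xi|^4=\tfrac85,\quad\E|\xi|^6=\tfrac{116}{35},\quad
\E\Re\xi^3=-\tfrac45,\quad\E\bigl(|\xi|^2\Re\xi^3\bigr)=-\tfrac{64}{35}.
\end{equation}
Put $\sigma=(\sigma',\sigma_z)=-\nabla u_R$ on $\Delta_0$, and define
\[
\tau_0=\av{|\sigma|^2}=\frac{T(R)}{|R|},\qquad
\gamma=15\tau_0-1,\qquad
\beta=\frac{\av{|\sigma'|^2}}{\tau_0}.
\]

\begin{lemma}\label{lem:model}
The field $\sigma$ takes values in $C(\Delta_0)$. Moreover,
\[
0.064\le\gamma\le0.082,\qquad0.026\le\beta\le0.064 .
\]
\end{lemma}

\begin{proof}
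Each wall lies in a symmetry plane of $R$. Let $\nu$ be its unit normal pointing into $\Delta_0$, and let $t>0$. The set $\{x:x+t\nu\in R,\ x\cdot\nu>-t/2\}$ lies in $R$, by convexity and symmetry. On this set $u_R(x)-u_R(x+t\nu)$ is harmonic, with nonnegative boundary values. Hence $\sigma\cdot\nu\ge0$ in $\Delta_0$, which is the first assertion.

By reflection, $u_R$ solves the mixed problem on $\Delta_0$, with a Dirichlet condition on the base and Neumann conditions on the walls. Therefore $\tau_0\ge\av{2v-|\nabla v|^2}$ whenever $v$ vanishes on the base. Also, if $\dv\zeta=1$ and $\zeta$ is tangent to the walls, then
\begin{equation}\label{eq:orth}
\av{\zeta\cdot\sigma}=\tau_0\le\av{|\zeta|^2}.
\end{equation}

Take $v_0=(1-z^2)/6$ and $v_1=z(1-z)(|x'|^2-y_0z^2)$. By \eqref{eq:mom},
\[
\av{2v_0-|\nabla v_0|^2}=\tfrac1{15},\quad\av{v_1}=0,\quad
\av{\nabla v_0\cdot\nabla v_1}=\tfrac{y_0}{21},\quad
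\av{|\nabla v_1|^2}=\tfrac{y_0}{21}\bigl(1+\tfrac{43}{10}y_0\bigr).
\]
Optimizing over $v_0+tv_1$ gives $\gamma\ge5y_0/(7+30.1y_0)>0.064$.

Next let $\chi=|\xi|^2-1$ and $V=\frac14\bigl(\xi(|\xi|^2-2)+\bar\xi^{\,2}\bigr)$. Then $\dv_\xi V=\chi$, and $V$ is tangent to $\partial K_*$. Thus $\zeta_1=z^4\chi\,x-7\sqrt{y_0}\,z^5(V,0)$ is divergence free and tangent to the walls. From \eqref{eq:mom},
\[
\E(V\cdot\xi)=-\tfrac3{10},\qquad
\E|V|^2=-\E(\chi V\cdot\xi)=\tfrac9{70},\qquad
\E(\chi^2|\xi|^2)=\tfrac{39}{35}.
\]
Consequently
\[
\av{|x/3|^2}=\tfrac{1+y_0}{15},\qquad
\av{\zeta_1\cdot x/3}=\tfrac3{10}y_0,\qquad
\av{|\zeta_1|^2}=\tfrac3{13}\bigl(\tfrac35+\tfrac{129}{14}y_0\bigr).
\]
Optimizing \eqref{eq:orth} over $x/3+t\zeta_1$ gives $\gamma\le y_0-1.35\,y_0^2/\av{|\zeta_1|^2}<0.082$.

Finally, we bound $\beta$ by two moments. Testing the mixed problem with $v_0$ shows that $f=\sigma_z-z/3$ is orthogonal to $z$. Hence $\gamma/15=\av{f^2}+\beta\tau_0$. The choice $\zeta=x/3$ in \eqref{eq:orth} gives $\av{\sigma'\cdot x'/3}=\gamma/15$, so Cauchy--Schwarz yields $\gamma^2\le y_0\beta(1+\gamma)$.

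Let $j$ be the gauge of the base triangle, and choose $\zeta=(0,z-j(x'))$. The function $f_1=z-j(x')-z/3$ is orthogonal to $z$, with $\av{f_1^2}=1/30$, and \eqref{eq:orth} gives $\av{ff_1}=\gamma/15$. Thus $\av{f^2}\ge2\gamma^2/15$. Altogether,
\[
\frac{\gamma^2}{y_0(1+\gamma)}\le\beta\le\frac{\gamma-2\gamma^2}{1+\gamma},
\]
and the bounds on $\beta$ follow from those on $\gamma$.
\end{proof}

\subsection*{Two fluxes on a general cell}

Let $\Delta$ have apex $0$ and base vertices $p_1,p_2,p_3$, with mean $\bar p$. Set $\beta'=\beta/(4y_0)\le0.11$ and
\begin{equation}\label{eq:tau}
\tau(\Delta)=(1-\beta)|\bar p|^2+\frac{\beta'}3\sum_{i=1}^3|p_i-\bar p|^2 .
\end{equation}
Define
\begin{equation}\label{eq:EG}
E(\Delta)=|\Delta|\min\Bigl\{\tau_0\,\tau(\Delta),\ \frac1{15}\Bigl(\frac{3|\Delta|}{\omega(\Delta)}\Bigr)^{2/3}\Bigr\},
\qquad
G(\Delta)=F(\Delta)^{5/3}\Bigl(\frac{3E(\Delta)}{\tau_0}\Bigr)^{-2/3}.
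\end{equation}
The quantity $G$ is invariant under similarities.

\begin{lemma}\label{lem:flux}
Let $Q\subset\Delta$ be a three-dimensional convex polyhedron containing the base of $\Delta$. If $u\in H^1(Q)$ is nonnegative and vanishes on the base, then
\[
\int_Q\bigl(2u-|\nabla u|^2\bigr)\le E(\Delta).
\]
\end{lemma}

\begin{proof}
Suppose that $\zeta\in L^2(\Delta;\R^3)$ takes values in $C=C(\Delta)$, and that $\dv\zeta\ge1$ in distributions. Let $g_k\ge0$ be the affine inequalities defining the faces of $Q$ other than the base. A ray that starts at an interior point of such a face and has direction in $C$ hits the base, where $g_k\ge0$. Hence $\nabla g_k\cdot\zeta\ge0$.

Test $\dv\zeta\ge1$ with $u\prod_k\min\{1,g_k/t\}\in H^1_0(Q)$. The terms containing derivatives of the cutoffs have a favorable sign. Letting $t\downarrow0$, we get $\int_Qu\le-\int_Q\zeta\cdot\nabla u$, and so
\[
\int_Q(2u-|\nabla u|^2)\le\int_\Delta|\zeta|^2 .
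\]

We make two choices of $\zeta$. First, let $L$ be a linear map taking $\Delta_0$ onto $\Delta$, and put $\zeta=L\sigma\circ L^{-1}$. It is admissible by Lemma \ref{lem:model}. Threefold symmetry gives $\av{\sigma\otimes\sigma}=\tau_0\operatorname{diag}(\frac\beta2,\frac\beta2,1-\beta)$. Therefore $\int_\Delta|\zeta|^2=|\Delta|\tau_0\tau(\Delta)$.

Second, choose $r$ so that $|C\cap B_r|=|\Delta|$. By the theorems of Brenier and McCann \cite{B,M}, there is a convex function $\varphi$ whose gradient carries Lebesgue measure on $\Delta$ to Lebesgue measure on $C\cap B_r$, and its pointwise Hessian has determinant $1$ almost everywhere. The singular part of $\dv\nabla\varphi$ is nonnegative. By the arithmetic--geometric mean inequality, $\zeta=\nabla\varphi/3$ is admissible. Its energy is $|\Delta|r^2/15$, with $r^3=3|\Delta|/\omega(\Delta)$.
\end{proof}

\subsection*{Weighted cells}

Let $P$ be a convex polyhedron whose $N$ faces are all triangles. Let $F_i$, $n_i$ and $d_i$ be the area, the outer unit normal and the inward signed distance function of the $i$th face. Write $j\sim i$ when two faces share an edge. For $w\in(0,\infty)^N$, set
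\[
\Delta_i=\{0\le d_i/w_i\le d_j/w_j\ \text{ for }j\sim i\},\qquad
Q_i=\{x\in P:d_i/w_i\le d_j/w_j\ \text{ for all }j\}.
\]
The $Q_i$ tile $P$. Each $Q_i$ contains the $i$th face and lies in $\Delta_i$.

Let $\ell_{ij}$ and $\theta_{ij}$ be the length and the interior dihedral angle of the edge between faces $i$ and $j$. The wall of $\Delta_i$ through this edge meets the base at an angle with cotangent
\[
c_{ij}=\frac{w_j/w_i+\cos\theta_{ij}}{\sin\theta_{ij}} .
\]
If $m_i=\sum_{j\sim i}\ell_{ij}c_{ij}$ is positive, then $\Delta_i$ is a cell of height $h_i=2F_i/m_i$, and we put $G_i=G(\Delta_i)$ and $\omega_i=\omega(\Delta_i)$. Otherwise $\Delta_i$ is unbounded, and we put $G_i=\omega_i=0$.

\begin{proposition}[Mixed-cell relaxation]\label{prop:relax}
For every $w$ we have $\sum_i\omega_i\ge4\pi$. If all $\Delta_i$ are bounded, then
\[
T(P)\le\sum_iE(\Delta_i)=\frac{\tau_0}3\sum_iF_i^{5/2}G_i^{-3/2}.
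\]
\end{proposition}

\begin{proof}
Given $x\ne0$, choose $i$ to maximize $n_i\cdot x/w_i$. The maximum is positive, so $x$ lies in
\[
C_i=\{x:n_i\cdot x>0,\ n_i\cdot x/w_i\ge n_j\cdot x/w_j\text{ for }j\sim i\}.
\]
The section of $C_i$ by the plane $n_i\cdot x=1$ is cut out by three half-planes, which have the edge normals of the face and support numbers $c_{ij}$. It is a null set if $m_i\le0$. If $m_i>0$, the closure of $C_i$ is $C(\Delta_i)$. This proves the first claim.

For the second, split the integral in \eqref{eq:T}, with $v=u_P$, over the $Q_i$ and apply Lemma \ref{lem:flux}.
\end{proof}

For $P=R$ with equal weights, both inequalities are equalities. For a general $P$, the weights are chosen by the following alternative.

\begin{lemma}\label{lem:weights}
For every $c>0$ there are weights such that either $G_i\ge cF_i$ for all $i$, or $G_i\le cF_i$ for all $i$.
\end{lemma}

\begin{proof}
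Since $\tau(\Delta_i)\ge(1-\beta)h_i^2$ and $\omega_i\le F_i/h_i^2$, we have $G_i=O(h_i^{-2})$. Hence $G_i$ is continuous in $w$, including where $m_i=0$.

The $c_{ij}$ are bounded below. So $h_i\to0$ whenever $w_j/w_i\to\infty$ for some $j\sim i$. In this limit the numbers $h_ic_{ij}$ remain bounded, and hence so does $\tau(\Delta_i)$. Thus $G_i\ge F_i(h_i\tau(\Delta_i))^{-2/3}\to\infty$.

Write $w_i=e^{t_i}$ and $f_i(t)=G_i-cF_i$. We have shown that there is $K>0$ such that $f_i>0$ whenever $t_j-t_i\ge K$ for some $j\sim i$. By Brouwer's theorem, the map sending $t$ to the nearest point of $[-NK,NK]^N$ to $t+f(t)$ has a fixed point in this cube. At the fixed point, $f_i>0$ forces $t_i=NK$, and $f_i<0$ forces $t_i=-NK$.

It follows that $|t_i-t_j|<K$ for adjacent faces. Therefore the values $NK$ and $-NK$ cannot both occur, and the $f_i$ cannot take both signs.
\end{proof}

\section{The angular inequality}\label{sec:angle}

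The equilateral triangle $\sqrt y\,K_*\times\{1\}$ has area $3\sqrt3\,y$. It subtends at the origin the solid angle $3\sqrt3\,I(y)$, where
\[
I(y)=\int_0^y\frac{\dd t}{(1+t)\sqrt{1+4t}}
=\frac2{\sqrt3}\Bigl(\arctan\sqrt{\tfrac{1+4y}3}-\frac\pi6\Bigr).
\]
The function $I'$ is decreasing and convex. Put
\[
I_0=I(y_0)=\frac\pi{15\sqrt3}\approx0.120920,\qquad
s_0=\frac1{I'(y_0)}\approx1.442008,\qquad
s=\Bigl(1-\frac{2\beta}3\Bigr)s_0 .
\]
By Lemma \ref{lem:model},
\begin{equation}\label{eq:s}
1.38\le s\le1.4171,\qquad B:=sI_0-y_0>0.02097,\qquad(1+\gamma)^{2/3}>1.042 .
\end{equation}

\begin{theorem}\label{thm:angle}
Every cell satisfies
\[
\cD(\Delta):=G(\Delta)-A_0-s\Bigl(\omega(\Delta)-\frac\pi5\Bigr)\ge0 .
\]
If $\cD(\Delta_k)\to0$, then $\Delta_k$ converges to $\Delta_0$ up to similarities.
\end{theorem}

We prepare the proof in four steps.

\subsection*{Step 1: Centering the cone}

Among unit vectors $e$ with all $e\cdot p_i\ge0$, choose one maximizing $\prod_ie\cdot p_i$. The Lagrange condition reads $\sum_ip_i/(e\cdot p_i)=3e$. Take $e$ as the $z$-axis. The section of $C(\Delta)$ at $z=1$ is then a triangle $K$ with centroid $0$; call its vertices $\eta_i$.

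After a dilation, the base lies in a plane $z+g\cdot x'=1$. Thus
\[
p_i=\frac{(\eta_i,1)}{1+x_i},\qquad x_i=g\cdot\eta_i>-1,\qquad\sum_ix_i=0 .
\]
We put
\[
\Pi=\prod_i(1+x_i)\le1,\qquad v=\frac13\sum_ix_i^2<2 .
\]

Up to an isometry, $K$ is the image of a rotated copy of $K_*$ under $\xi\mapsto a\xi+b\bar\xi$, with $a>b\ge0$. Define
\[
y=a^2-b^2,\qquad\eps=2b^2,\qquad\kappa=ab,\qquad\Lambda=2(a+b)^2 .
\]
Then $|K|=3\sqrt3\,y$, and $K$ is equilateral exactly when $\eps=0$. The matrix $\frac13\sum\eta_i\otimes\eta_i$ has trace $4(y+\eps)$ and largest eigenvalue $\Lambda$. Also $|\eta_i|^2\le2\Lambda$, and the three numbers $|\eta_i|^2$ have standard deviation $4\sqrt2\,\kappa$. We shall use
\begin{equation}\label{eq:kL}
v\le\Lambda|g|^2,\qquad
\kappa^2=\tfrac14\eps(2y+\eps),\qquad
\Lambda=2(y+\eps)+4\kappa\le2.8y+4.9\eps .
\end{equation}

Let $\Phi=\omega(\Delta)/|K|$, which is the mean of $(1+|\eta|^2)^{-3/2}$ over $K$. We have $3|\Delta|=|K|/\Pi$ and $F(\Delta)=3|\Delta|\sqrt{1+|g|^2}$. Hence \eqref{eq:EG} gives
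\[
\cD(\Delta)=|K|\bigl(\max\{H_1,H_2\}-H\bigr),
\]
where
\begin{equation}\label{eq:H}
\begin{gathered}
H=s\Phi-\frac By,\qquad
H_1=\Bigl(\frac{\Pi^{3/2}\tau(\Delta)}{(1+|g|^2)^{5/4}}\Bigr)^{-2/3},\\
H_2=(1+\gamma)^{2/3}\Phi^{4/9}\,U,\qquad
U=(1+|g|^2)^{5/6}\Pi^{-5/9}\ge1 .
\end{gathered}
\end{equation}

\subsection*{Step 2: The solid angle of a centered triangle}

\begin{lemma}\label{lem:solid}
Put $\delta=I(y)/y-\Phi$. Then
\begin{equation}\label{eq:delta}
\delta\ge\tfrac32\,\eps\,(1+2.4y+1.2\eps)^{-5/2},\qquad
\Phi\le\bigl(1+\tfrac34(y+\eps)\bigr)^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $m(t)$ be the proportion of $K$ on which $|\eta|^2>t$, minus the same proportion for $\sqrt y\,K_*$. Steiner symmetrization parallel to a side preserves centered triangles of given area, and it does not decrease their area inside any disk about $0$. Iterated, it leads to the equilateral triangle \cite{PS}. Hence $m\ge0$.

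By \eqref{eq:mom} and threefold symmetry, the means of $|\eta|^2$ and $|\eta|^4$ over $K$ are $y+\eps$ and $2.4(y+\eps)^2-0.8y^2$. Therefore
\[
\int_0^\infty m=\eps,\qquad
\int_0^\infty t\,m=\eps(2.4y+1.2\eps),\qquad
\delta=\frac32\int_0^\infty(1+t)^{-5/2}m(t)\dd t .
\]
Jensen's inequality gives the first estimate.

The longest side of $K$ has length $\ell$ with $\ell^2\ge12(y+\eps)$. The coordinate along this side has density at most $2/\ell$ on $K$. Thus
\[
\Phi\le\frac2\ell\int_{-\ell/4}^{\ell/4}(1+t^2)^{-3/2}\dd t=(1+\ell^2/16)^{-1/2}.\qedhere
\]
\end{proof}

\subsection*{Step 3: Localization}

If $H_2>H$, then $\cD(\Delta)>0$. From now on we assume that
\begin{equation}\label{eq:near}
H_2\le H .
\end{equation}
By \eqref{eq:s} we then have $1.042\,\Phi^{4/9}\le s\Phi-B/y$. This implies $\Phi>0.57$. Since $\Phi\le1$, it also implies $y\ge B/(s-1.042)>0.062$, and so $\Phi\le I(0.062)/0.062<0.92$.

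On $[0.57,0.92]$, concavity gives $1.042\,\Phi^{4/9}\ge0.498+0.55\Phi$. Put $\Gamma=H-0.498-0.55\Phi$. Then \eqref{eq:near} yields
\begin{equation}\label{eq:Gamma}
0\le(0.498+0.55\Phi)(U-1)\le\Gamma\le\Gamma_0(y)-0.83\,\delta,
\end{equation}
where
\[
\Gamma_0(y)=\frac{(s-0.55)(I(y)-I_0)+y_0-0.55I_0}{y}-0.498 .
\]

To bound $\Gamma_0$ from above, we may take $s=1.38$ for $y\le y_0$ and $s=1.4171$ for $y\ge y_0$. The numerator is concave. Its tangents at $y_0$ and at $0.18$, where $I(0.18)\approx0.143745$, show that $\Gamma_0\le0.054$ for $y\le0.2$. Its tangent at $0.2$ has a positive intercept, so the upper bound is decreasing for $y\ge0.2$. It is negative at $y=0.42$. Hence $y<0.42$, and on each interval $[y^-,y^+]$ of the following table we have $\Gamma_0\le\bar\Gamma$.
\[
\begin{array}{cc|c|ccc|ccc}
y^-&y^+&I(y^+)&\bar\Gamma&\bar\eps&r&k&\bar m&M\\\hline
0.062&0.20&0.156415&0.054&0.16&0.414&0.208&-0.003&0\\
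0.20&0.22&0.168602&0.053&0.17&0.379&0.154&0.003&0.006\\
0.22&0.24&0.180338&0.051&0.18&0.348&0.105&0.009&0.011\\
0.24&0.26&0.191652&0.048&0.18&0.326&0.069&0.013&0.016\\
0.26&0.29&0.207893&0.044&0.18&0.296&0.020&0.019&0.023\\
0.29&0.33&0.228301&0.036&0.17&0.266&-0.030&0.022&0.032\\
0.33&0.42&0.269756&0.025&0.15&0.211&-0.126&0.026&0.047
\end{array}
\]
The last three columns will be used at the end of the proof. The entries $\bar\eps$ and $r$ satisfy
\[
r\le\tfrac32(1+2.4y^++1.2\bar\eps)^{-5/2},\qquad0.83\,r\bar\eps>\bar\Gamma .
\]

\begin{lemma}\label{lem:local}
Under \eqref{eq:near}, in the row containing $y$ we have
\begin{equation}\label{eq:local}
\eps<\bar\eps,\qquad\delta\ge r\eps,\qquad0\le\Gamma\le\bar\Gamma-0.83\,r\eps .
\end{equation}
Moreover,
\begin{equation}\label{eq:v}
v\le\frac{\Lambda\Gamma}{0.61\Lambda+0.7},\qquad v\le0.04 .
\end{equation}
\end{lemma}

\begin{proof}
Since $\Gamma\ge0$ and $y<0.42$, we have $\Phi\ge(0.498+B/0.42)/(s-0.55)>0.64$. So $\eps<2$, by \eqref{eq:delta}.

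The function $\eps\mapsto\frac32\eps(1+2.4y^++1.2\eps)^{-5/2}$ first increases and then decreases. It exceeds $\bar\Gamma/0.83$ at $\bar\eps$, and also at $2$, where it is larger than $0.073$. Thus \eqref{eq:delta} and \eqref{eq:Gamma} force $\eps<\bar\eps$, and \eqref{eq:local} follows.

As $\Phi>0.64$, \eqref{eq:Gamma} gives $U-1\le\Gamma/0.85<0.064$. Hence $|g|^2<0.078$ and $\Pi>0.894$. Because $\sum x_i=0$,
\begin{equation}\label{eq:Pi}
\Pi=1-\tfrac32v+x_1x_2x_3,\qquad|x_1x_2x_3|\le v^{3/2}/\sqrt2 .
\end{equation}
The resulting upper bound for $\Pi$ decreases on $0\le v\le2$, so $v<0.082$. In these ranges,
\[
(1+|g|^2)^{5/6}\ge1+0.827|g|^2,\qquad
\Pi^{-5/9}\ge1+\tfrac59(1-\Pi)\ge1+0.72v .
\]
Therefore $0.7|g|^2+0.61v\le\Gamma$. Together with \eqref{eq:kL}, this is the first part of \eqref{eq:v}.

If $v>0.04$, it follows that $\Lambda(\Gamma-0.0244)>0.028$. In the first five rows, however, this product is at most $(0.812+4.9\eps)(0.0296-0.24\eps)_+<0.025$. In the last two it is at most $2.1\cdot0.0116<0.025$.
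\end{proof}

\subsection*{Step 4: Tilting the base}

For $g=0$, formula \eqref{eq:tau} reduces to
\[
\tau_c=1-\beta+\beta\,\frac{y+\eps}{y_0}.
\]
Since $y>0.062$, we have $\tau_c\ge0.96$.

\begin{lemma}\label{lem:tilt}
Under \eqref{eq:near},
\begin{equation}\label{eq:tilt}
H_1\ge1-\tfrac23(\tau_c-1)-\tfrac18\eps(2y+\eps)-1.6\,(\Lambda-0.69)_+\,\Gamma .
\end{equation}
If $y=y_0$, $\eps=0$ and $g\ne0$, then $H_1>1$.
\end{lemma}

\begin{proof}
We have $\Pi p_i=(\bar w+\vartheta_i)(\eta_i,1)$, with
\[
\bar w=1-\frac v2,\qquad\vartheta_i=-x_i+(x_i^2-v),\qquad\sum_i\vartheta_i=0 .
\]
The numbers $x_i^2-v$ have root mean square $v/\sqrt2$. So the root mean square $\vartheta$ of the $\vartheta_i$ is at most $\sqrt v+v/\sqrt2$. Inserting these expressions in \eqref{eq:tau} gives
\[
\Pi^2\tau(\Delta)=\bar w^2\tau_c+(1-\beta-\beta')\Bigl|\frac13\sum\vartheta_i\eta_i\Bigr|^2
+\beta'\Bigl(\vartheta^2+\frac13\sum(2\bar w\vartheta_i+\vartheta_i^2)|\eta_i|^2\Bigr).
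\]
By Cauchy--Schwarz and the facts listed in Step 1,
\[
\Pi^2\tau(\Delta)\le\bar w^2\tau_c+\bigl((1-\beta+\beta')\Lambda+\beta'\bigr)\vartheta^2+8\sqrt2\,\beta'\kappa\vartheta .
\]
Here $1-\beta+\beta'\le1.0457$ and $\beta'\le0.11$. For $v\le0.04$, \eqref{eq:Pi} gives $\Pi\ge1-1.642v$, whence
\[
\frac{\bar w^2}{\sqrt\Pi}\le1-0.149v,\qquad
\frac{\vartheta^2}{\sqrt\Pi}\le1.348v,\qquad
\frac{\vartheta}{\sqrt\Pi}\le1.181\sqrt v .
\]
Using $\tau_c\ge0.96$, we obtain
\[
\Pi^{3/2}\tau(\Delta)\le\tau_c+X,\qquad X=(1.41\Lambda+0.01)v+1.47\kappa\sqrt v .
\]
Since $(1+|g|^2)^{5/4}\ge1+1.25|g|^2$ and $t^{-2/3}\ge1-\frac23(t-1)$, it follows that
\begin{equation}\label{eq:H1}
H_1\ge1-\tfrac23(\tau_c-1)-\frac23\cdot\frac{X-1.2|g|^2}{1+1.25|g|^2}.
\end{equation}

If $y=y_0$ and $\eps=0$, then $\tau_c=1$, $\kappa=0$, $\Lambda=2y_0$ and $X\le0.13|g|^2$. This proves the last assertion.

In general we use $|g|^2\ge v/\Lambda$ and $0.98\kappa\sqrt v\le\frac12\kappa^2+0.4802v$ to get
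\[
\tfrac23(X-1.2|g|^2)\le\tfrac12\kappa^2+\bigl(0.94\Lambda^2+0.49\Lambda-0.8\bigr)\frac v\Lambda .
\]
The quadratic on the right is at most $1.6(\Lambda-0.69)(0.61\Lambda+0.7)$, because the difference $0.036\Lambda^2-0.04344\Lambda+0.0272$ has no real zero. Now \eqref{eq:kL}, \eqref{eq:v} and \eqref{eq:H1} give \eqref{eq:tilt}.
\end{proof}

\subsection*{Step 5: Proof of Theorem \ref{thm:angle}}

\begin{proof}
We continue to assume \eqref{eq:near}. Put
\[
\rho(y)=\int_{y_0}^y\bigl(1-s_0I'(t)\bigr)\dd t .
\]
Substituting $s=(1-2\beta/3)s_0$ and $\Phi=I(y)/y-\delta$ into \eqref{eq:H} gives the identity
\[
1-\tfrac23(\tau_c-1)-H
=\Bigl(1-\frac{2\beta}3\Bigr)\frac{\rho(y)}y+s\delta
-\frac{2\beta}{3y_0}\Bigl(\eps+\frac{(y-y_0)^2}y\Bigr).
\]
Since $I'$ is convex, $\rho(y)/(y-y_0)^2$ is decreasing. Its value at $0.42$ exceeds $0.79$. With $\beta\le0.064$, we deduce
\[
1-\tfrac23(\tau_c-1)-H\ge0.46\,\frac{(y-y_0)^2}y+1.38\,\delta-0.2925\,\eps .
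\]

The table entry $k$ satisfies $k\le1.38r-0.2925-(2y^++\bar\eps)/8$. Hence \eqref{eq:kL}, \eqref{eq:local} and \eqref{eq:tilt} give
\begin{equation}\label{eq:final}
H_1-H\ge0.46\,\frac{(y-y_0)^2}y+k\eps
-1.6\,(2.8y^+-0.69+4.9\eps)_+\,(\bar\Gamma-0.83\,r\eps).
\end{equation}
The first term on the right is at least $M$.

Suppose that the positive part in \eqref{eq:final} is nonzero. The entry $\bar m$ is an upper bound, on the whole real line, for the concave quadratic
\[
\eps\longmapsto1.6\,(2.8y^+-0.69+4.9\eps)(\bar\Gamma-0.83\,r\eps)-k\eps .
\]
So $H_1-H\ge M-\bar m$, which is positive in every row.

Suppose instead that the positive part vanishes. This happens only in the first three rows, where $k>0$. Then $H_1>H$ unless $y=y_0$ and $\eps=0$. In this last case $H=1$, and Lemma \ref{lem:tilt} gives $H_1>H$ unless $g=0$.

We have shown that $\cD(\Delta)>0$ unless $\Delta$ is similar to $\Delta_0$. For $\Delta_0$ itself $H_1=H=1$, so $\cD\ge0$ in all cases.

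Finally, let $\cD(\Delta_k)\to0$. We have $\cD=G+3\sqrt3\,B-s\omega$, with $G>0$ and $\omega<2\pi$. So $\omega(\Delta_k)$ stays away from $0$, and $G(\Delta_k)$ is bounded. Since $G\ge|K|^{5/9}\omega^{4/9}U$, the quantities $y$, $|g|$ and $1/\Pi$ are bounded. So is $1/y$, because $|K|\ge\omega$, and so is $\eps$, by \eqref{eq:delta}. Every subsequence of the normalized cells therefore accumulates, up to rotations, at a cell with $\cD=0$. That cell is congruent to $\Delta_0$.
\end{proof}

\section{Proof of the main inequality}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
First let all faces of $P$ be triangles, so that $N=2n-4$. Define $c_P>0$ by
\[
T(P)=\frac{\tau_0}3\,c_P^{-3/2}\,S(P).
\]
Since $T(R)=\tau_0S(R)/3$, we have
\begin{equation}\label{eq:cP}
c_PS(P)=S(R)\bigl(J(R)/J(P)\bigr)^{2/3}.
\end{equation}

Take $c>c_P$, and choose weights by Lemma \ref{lem:weights}. If $G_i\ge cF_i$ for all $i$, then all the $\Delta_i$ are bounded. Proposition \ref{prop:relax} then gives $T(P)\le\frac{\tau_0}3c^{-3/2}S(P)$, which is impossible. Hence $G_i\le cF_i$ for all $i$.

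Put $\cD_i=G_i-A_0-s(\omega_i-\pi/5)$. This number is nonnegative for bounded cells, by Theorem \ref{thm:angle}. For unbounded ones it equals $3\sqrt3\,B>0$. Summing, and using $\sum\omega_i\ge4\pi$, we obtain
\begin{equation}\label{eq:master}
cS(P)\ge\sum_iG_i\ge S(R)+3\sqrt3\,B\,(20-N)+\sum_i\cD_i .
\end{equation}
Here $20-N=2(12-n)$, and
\[
\frac{6\sqrt3\,B}{S(R)}=\frac B{10y_0}>\frac1{70}.
\]
Letting $c\downarrow c_P$ in \eqref{eq:master} and using \eqref{eq:cP} proves \eqref{eq:main}.

An arbitrary $P$ is the limit of polyhedra $P_k$ with $n$ vertices and triangular faces, obtained by moving the vertices into general position. Both $T$ and $S$ are homogeneous and monotone under inclusion of convex bodies, so they are continuous in the Hausdorff metric. Thus \eqref{eq:main} holds for $P$.

Suppose now that $J(P)=J(R)$. Then $n=12$. Apply \eqref{eq:master} to $P_k$ with $c=c_{P_k}+1/k$. By \eqref{eq:cP}, all twenty numbers $\cD_i$ tend to zero. So the cells are eventually bounded, and by Theorem \ref{thm:angle} each of them converges to $\Delta_0$ up to similarity.

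In particular, the faces of $P_k$ become equilateral. By connectedness, the ratio of any two edge lengths tends to $1$. Each dihedral angle of $P_k$ is the sum of the base angles of two adjacent cells, so it tends to the dihedral angle of $R$.

Pass to a subsequence of fixed combinatorial type along which the vertices converge. Let $R'$ be the regular icosahedron that has one limiting triangle as a face and lies on the same side of it as $P$. Proceeding across edges, we see that every limiting triangle is a face of $R'$, and that every face of $R'$ occurs. Hence $P=R'$. The converse follows from the invariance of $J$ under similarities.
\end{proof}

\section{Two consequences}\label{sec:cons}

\begin{proof}[Proof of Corollary \ref{cor:ball}]
Among convex polyhedra with twelve vertices on a sphere, the regular icosahedron has the largest surface area; see \cite{FT} and the account in \cite{DHL}.

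Let $P$ lie in the ball and have at most twelve vertices. Move its vertices to the sphere along rays from an interior point of $P$, and add vertices if necessary. This produces an inscribed polyhedron with twelve vertices that contains $P$. Hence $S(P)$ is at most the surface area of the inscribed regular icosahedron. Theorem \ref{thm:main} now gives the assertion, including the equality case.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:eig}]
The Kohler--Jobin inequality \cite{Br} says that $\lambda_1^{5/2}T$ is least for the ball. In $\R^3$ it reads $\lambda_1^{5/2}T\ge4\pi^6/45$. By Theorem \ref{thm:main} and Lemma \ref{lem:model},
\[
J(P)\le J(R)=\frac{1+\gamma}{45\,S(R)^{3/2}}\le\frac{1.082}{45\,S(R)^{3/2}},\qquad S(R)=60\sqrt3\,y_0 .
\]
Therefore
\[
\lambda_1(P)S(P)\ge\pi^2\Bigl(\frac{4\pi S(R)^{3/2}}{1.082}\Bigr)^{2/5}>134 .\qedhere
\]
\end{proof}

\end{document}
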